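\documentclass[oneside]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\e{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\MA{\operatorname{MA}}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title[Sandpiles and the Monge--Amp\`ere equation]{Sandpiles, tropical hypersurfaces and the Monge--Amp\`ere equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{sandpile model, discrete superharmonic functions, tropical hypersurfaces, Monge--Amp\`ere equation, scaling limits}

\begin{abstract}
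Put $2n-1$ grains at each lattice point of a large convex domain $L\Omega\subset\RR^n$, $n\geq2$, add $N$ grains, and relax. For fixed $N$ and suitably rounded positions we prove that the sites with fewer than $2n-1$ grains converge to a tropical hypersurface. This was known for $n=2$.

Our main result concerns $N$ independent random grains with a bounded density $\rho$. Whenever $1\ll N\ll L^n$, the toppling function divided by $LN^{1/n}$ converges to the concave solution of
$$\det(-D^2F)=\rho,\qquad F|_{\partial\Omega}=0.$$
This confirms a prediction of E. Lupercio and M. Shkolnikov in the whole dilute range and in every dimension. The law persists if we first remove a grain from each site with any probability $\e<1$. Then $\rho$ is multiplied by the probability that a single grain causes an infinite avalanche.
\end{abstract}

\maketitle

\section{Introduction. Sandpiles near the maximal stable state}

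Let $n\geq 2$. We write $x\sim y$ for neighbors in $\ZZ^n$ and put $\Delta g(x)=\sum_{y\sim x}(g(y)-g(x))$. Fix a compact convex set $\Omega\subset\RR^n$ with non-empty interior $\Omega^\circ$. For large $L$, let $\Omega_L$ be the set of sites of $\ZZ^n$ all of whose neighbors lie in $L\Omega$. The other sites are sinks.

A {\it state} $\phi:\Omega_L\to\ZZ_{\geq0}$ records the number of grains at each site. A site with at least $2n$ grains may {\it topple}, giving one grain to each neighbor. Toppling as long as possible leads to the state $\phi^\circ=\phi+\Delta H$. Here the {\it toppling function} $H$ counts the topplings at each site and vanishes outside $\Omega_L$.

\begin{definition}
A {\it tropical series} is a function $f(x)=\inf_{q\in\ZZ^n}(q\cdot x+a_q)$ with real coefficients $a_q$. Its {\it tropical hypersurface} $V(f)$ is the set of points of $\Omega^\circ$ where $f$ is not differentiable. For a finite set $P\subset\Omega^\circ$, we denote by $f_{\Omega,P}$ the least tropical series which is non-negative on $\Omega$ and satisfies $P\subset V(f)$.
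\end{definition}

We first consider a fixed number of added grains. A {\it rounding} of $P=\{p_1,\dots,p_k\}$ is a choice, for each large $L$, of sites $x_i$ with $x_i/L\to p_i$.

\begin{theorem}\label{th_trop}
Let $f=f_{\Omega,P}$ and $\phi=2n-1+\sum_i\delta_{x_i}$. Call the rounding {\it proper} if $H(x)/L-f(x/L)\to0$ uniformly on $\Omega_L$ as $L\to\infty$.
\begin{enumerate}
\item[(a)] For every rounding, $H(x)/L\geq f(x/L)-o(1)$ uniformly on $\Omega_L$.
\item[(b)] There is a proper rounding with $|x_i-Lp_i|$ bounded. All roundings are proper if $(p_1,\dots,p_k)$ avoids a countable union of hyperplanes in $\RR^{nk}$. If $\Omega$ is a lattice polytope, $P\subset\ZZ^n$ and $L\in\ZZ$, then $x_i=Lp_i$ is proper.
\item[(c)] For a proper rounding, the sets $L^{-1}\{\phi^\circ<2n-1\}$ converge to $V(f)$ in the Hausdorff sense, locally in $\Omega^\circ$. The measures $L^{1-n}\sum_x(2n-1-\phi^\circ(x))\delta_{x/L}$ converge vaguely in $\Omega^\circ$ to $-\tr D^2f$.
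\end{enumerate}
\end{theorem}

Such patterns were observed in the plane by S. Caracciolo, G. Paoletti and A. Sportiello \cite{CPS}. For $n=2$ their convergence was proved by N. Kalinin and M. Shkolnikov \cite{KS}, who also treat unbounded domains and explain why the rounding matters. Kalinin \cite{K} constructed the solitons in $\ZZ^n$ and named the extension of \cite{KS} to higher dimensions as the goal of that work. Tropical series in $\RR^n$ are studied in \cite{KS2}.

Our main aim is to understand many random grains, added to a background which may itself be random.

\begin{definition}
Let $\zeta:\ZZ^n\to\{0,1\}$, and call the sites with $\zeta=1$ {\it holes}. A {\it box} $B$ is a product of finite integer intervals, and $\partial B$ is the set of sites outside $B$ with a neighbor in $B$. The box is a {\it trap} if $\partial B$ consists of holes. A site is {\it live} if it is not a hole and lies in no trap. When the sites are holes independently with probability $\e$, we denote by $\theta=\theta(\e)$ the probability that the origin is live.
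\end{definition}

By Lemma~\ref{lem_trap}, $\theta$ is the probability that one grain added to the state $2n-1-\zeta$ on $\ZZ^n$ causes infinitely many topplings. It is positive for all $\e<1$, and $\theta=1-\e-O(\e^{2n})$.

For a concave function $G$, let $\partial^+G(E)$ be the set of slopes of its supporting affine functions at points of $E$. The {\it Monge--Amp\`ere measure} is the volume $\MA(G)(E)=|\partial^+G(E)|$. For smooth $G$ it has density $\det(-D^2G)$. For each finite measure $\mu$ on $\Omega^\circ$ there is a unique continuous concave function $F_\mu$ on $\Omega$ with $\MA(F_\mu)=\mu$ and $F_\mu|_{\partial\Omega}=0$, see \cite[Chapter 2]{Fi}.

\begin{theorem}\label{th_main}
Fix $\e\in[0,1)$ and a bounded probability density $\rho$ on $\Omega$. Put $\mu=\rho\,dx$ and $F=F_\mu$. Let the sites be holes independently with probability $\e$. Let $X_1,X_2,\dots$ be independent points with law $\mu$, independent of the holes. For $x\in\Omega_L$, let $\eta(x)$ be the number of $i\leq N$ such that $x$ is the site nearest to $LX_i$. Consider the state
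$$\phi=2n-1-\zeta+\eta.$$
If $N\to\infty$ and $N/L^n\to0$, then
$$\max_{x\in\Omega_L}\left|\frac{H(x)}{LN^{1/n}}-\theta^{1/n}F\Big(\frac xL\Big)\right|\to0\quad\text{in probability.}$$
Moreover, the measures $(L^{n-1}N^{1/n})^{-1}\sum_x(\phi-\phi^\circ)(x)\,\delta_{x/L}$ converge to $-\theta^{1/n}\tr D^2F$, vaguely in $\Omega^\circ$ and in probability.
\end{theorem}

For example, for the uniform density on the unit ball, of volume $\omega_n$, we get $H(x)\approx(\theta N/\omega_n)^{1/n}(L^2-|x|^2)/2L$. In general, adding $p\ll1$ grains per site makes the pile lose an amount of order $p^{1/n}$ per site, far more than it received.

For $n=2$ and $\e=0$ this law was predicted by Lupercio and Shkolnikov \cite{LS}, who also anticipated the factor $N^{1/n}$. The closest earlier result is due to Kalinin, Lupercio, Serrano and Shkolnikov \cite{KLSS}. They prove that in the plane $N^{-1/2}f_{\Omega,P}\to F_\mu$ for generic sets $P$ of $N$ points approximating $\mu$, with a rate for the Monge--Amp\`ere measures and with singular $\mu$ allowed. They deduce the sandpile statement on polygons with rational slopes, for points away from the boundary, when $L$ is chosen large enough for each set $P$. This gives no explicit range of $L$ and $N$.

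The joint limit $N/L^2\to0$ was studied numerically by Serrano, Shkolnikov, Varypaev, Kalinin and Lupercio \cite{S}. They ask whether the invariance of the limit under area-preserving affine maps survives a small fraction of holes. By Theorem~\ref{th_main} it survives any fraction $\e<1$. Backgrounds with such holes were shown to be explosive in \cite{FLP}, see also \cite{BR2}. Random sandpiles of positive density lead instead to a non-explicit homogenized equation \cite{BR}.

The plan is as follows. Upper bounds for $H$ come from tropical series through the added grains (Sections~\ref{sec_series} and~\ref{sec_upper}). For lower bounds we do not follow waves and solitons as in \cite{KS,K}. In Section~\ref{sec_rigid} we slide paraboloids under an integer-valued function and extract from it a tropical polynomial. This is enough for Theorem~\ref{th_trop}.

The main difficulty in Theorem~\ref{th_main} is that the grains only have to lie {\it near} the hypersurface of this polynomial, so arguments based on generic position do not apply. We replace them by counting (Section~\ref{sec_count}). Let $s=L/N^{1/n}$ be the typical distance between grains. There are roughly $s^M$ relevant polynomials with $M$ monomials, and a random grain lies near a given hypersurface with probability roughly $1/s$. So there must be about as many monomials as grains at live sites. In the limit the number of monomials becomes the Monge--Amp\`ere measure.

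Section~\ref{sec_sharp} shows that neither dilution nor randomness can be dropped. We obtain no rate of convergence, and we do not describe the microscopic patterns along the hypersurfaces.

\section{Tropical series through given points}\label{sec_series}

\begin{lemma}[Least action principle, \cite{FLP}]\label{lem_action}
If $g:L\Omega\cap\ZZ^n\to\ZZ_{\geq0}$ satisfies $\phi+\Delta g\leq 2n-1$ on $\Omega_L$, then $H\leq g$. The same holds for relaxations on all of $\ZZ^n$.
\end{lemma}

Put $h(q)=\max_{y\in\Omega}(-q\cdot y)$. A tropical series $f$ is non-negative on $\Omega$ exactly when $a_q\geq h(q)$ for all $q$. In that case $q\cdot x+a_q\geq|q|\dist(x,\partial\Omega)$. So near an interior point only finitely many monomials come within a given distance of $f$. A slope $q$ is {\it active} at $x$ if $f(x)=q\cdot x+a_q$, and $x\in V(f)$ means that at least two slopes are active at $x$.

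The lowering argument below is a version of the one used for generic planar configurations in \cite{KP,KLSS}.

\begin{lemma}\label{lem_least}
Let $P\subset\Omega^\circ$ be finite, and let $c_q\geq h(q)$ be real numbers. Among the coefficient vectors $a\geq c$ whose hypersurface contains $P$ there is a least one. Call $q$ {\it raised} if $a_q>c_q$ for this vector.
\begin{enumerate}
\item[(a)] For each finite set $S$ of raised slopes, there are at least $|S|$ points of $P$ at which some slope of $S$ is active. In particular, at most $|P|$ slopes are raised.
\item[(b)] If $P\subset\ZZ^n$ and all $c_q$ are integers, then all $a_q$ are integers.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $a\geq c$ admissible if its hypersurface contains $P$. To get one such vector, add a large constant to the tropical polynomial $\sum_{p\in P}\min(0,(x-p)\cdot e_1)$ and give the missing slopes large coefficients.

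Let $a$ be the coordinatewise infimum of the admissible vectors. Suppose that only one slope $q$ is active for $a$ at some $p\in P$. The other monomials then exceed it at $p$ by at least some $\gamma>0$. An admissible $a'$ with $a'_q<a_q+\gamma$ also has only one active slope at $p$, which is absurd. So $a$ is admissible.

(a) Let $\mathcal A_p$ be the set of slopes active at $p$. If fewer than $|S|$ of these sets meet $S$, then the linear system $\sum_{q\in\mathcal A_p\cap S}v_q=0$, $p\in P$, has a non-zero solution $v\in\RR^S$. Its support $S'$ meets no $\mathcal A_p$ in exactly one element. Lower all $a_q$, $q\in S'$, by the same small amount. The active set at $p$ becomes $\mathcal A_p\cap S'$ if this is non-empty, and is unchanged otherwise. The new vector is admissible, contradicting minimality.

(b) The vector $(\lfloor a_q\rfloor)$ is admissible too.
\end{proof}

Taking $c=h$ we obtain $f_{\Omega,P}$. It vanishes on $\partial\Omega$. Indeed, let $\nu$ be an inner normal at $x\in\partial\Omega$. Then $q\cdot x+h(q)\leq\operatorname{diam}\Omega\cdot\dist(q,\RR_{\geq0}\nu)$. By Dirichlet's theorem infinitely many $q$ lie within any given distance of this ray, and only finitely many are raised. Being non-negative and upper semicontinuous, $f_{\Omega,P}$ is therefore continuous on $\Omega$.

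Now let $f$ be a series with integer coefficients which is non-negative on $L\Omega$, and let $x\in\Omega_L$. Comparing $f$ with a monomial active at $x$, we see that
\begin{equation}\label{eq_super}
\Delta f(x)\leq0,\quad\text{and}\quad\Delta f(x)\leq-1\text{ if two slopes are active at }x.
\end{equation}
For $Z\subset\Omega_L$, denote by $f_Z$ the series given by Lemma~\ref{lem_least} for the domain $L\Omega$, the set $Z$, and $c_q=\lceil Lh(q)\rceil$.

\begin{corollary}\label{cor_height}
The function $f_Z$ is integer-valued on $L\Omega\cap\ZZ^n$, and $\Delta f_Z\leq-1_Z$ on $\Omega_L$. On $L\Omega$ we have $0\leq f_Z\leq CL|Z|^{1/n}$, where $C$ depends only on $\Omega$.
\end{corollary}

\begin{proof}
Only the last bound needs proof, and $f_\emptyset=0$. For $Z\neq\emptyset$, some slope $q\in\{0,\dots,\lfloor|Z|^{1/n}\rfloor\}^n$ is not raised. Its monomial is at most $L|q|\operatorname{diam}\Omega+1$ on $L\Omega$.
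\end{proof}

\section{Integer-valued functions touched by paraboloids}\label{sec_rigid}

Let $R\geq1$ be an integer. In this section we assume that $\zeta$ is {\it $R$-sparse}: no line parallel to a coordinate axis contains $R$ consecutive holes. For $R=1$ this means that there are no holes. Put
$$A=nR^2,\qquad K=16nA^2,\qquad \square_r(z)=\{y\in\ZZ^n:|y-z|_\infty\leq r\}.$$

Touching from below by paraboloids is a standard tool for elliptic equations. It was applied to sandpile patterns by W. Pegden and C. Smart \cite{PS}, and integrality at a touching point is exploited in \cite{K2}. The appearance of boxes in the next lemma is familiar from bootstrap percolation \cite{AL}.

\begin{lemma}\label{lem_boxes}
Let $r\geq R$ be an integer and $w:\square_{r+1}(z)\to\ZZ_{\geq0}$. Suppose that $w(z)=0$ and $\Delta w\leq\zeta$ on $\square_r(z)$. Then each $y\in\square_{r-R}(z)$ with $w(y)>0$ lies in a trap $B$ whose sides have fewer than $R$ sites, and $w=0$ on $\partial B$.
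\end{lemma}

\begin{proof}
Write $\square=\square_r(z)$. If $y\in\square$ and $w(y)=0$, then $\sum_{y'\sim y}w(y')\leq\zeta(y)\leq1$. So $y$ has at most one neighbor with $w>0$, and if it has one, then $y$ is a hole. Hence the set $\square\cap\{w>0\}$ contains the fourth vertex of any unit square of which it contains three. If a box in this set is adjacent to a further site of the set, then completing squares extends the box by a whole layer. Thus each connected component $B$ of the set is a box, and $\partial B\cap\square$ consists of holes at which $w=0$.

Since $z\notin B$, some face of $\partial B$ lies in $\square$. Say it is orthogonal to $e_i$. By sparseness, the sides of $B$ in all directions $j\neq i$ have fewer than $R$ sites. Fix such a $j$. Then $B$ does not span $\square$ in direction $j$, so a face of $\partial B$ orthogonal to $e_j$ lies in $\square$. Hence the side in direction $i$ also has fewer than $R$ sites. If $B$ meets $\square_{r-R}(z)$, then all of $\partial B$ lies in $\square$.
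\end{proof}

\begin{lemma}\label{lem_touch}
Let $g:\ZZ^n\to\ZZ$ satisfy $\Delta g\leq\zeta$ on $\square_R(z)$. Suppose that $b\in\RR^n$ and
$$g(y)\geq g(z)+b\cdot(y-z)-\frac{|y-z|^2}{2K}\quad\text{for all }y\in\ZZ^n.$$
Then $|b-q|_\infty\leq A/K$ for some $q\in\ZZ^n$.
\end{lemma}

\begin{proof}
Put $\gamma=A/K$ and suppose, say, that $\dist(b_1,\ZZ)>\gamma$. After translating and subtracting an integer affine function, we may assume that $z=0$, $g(0)=0$, $\gamma<b_1<1-\gamma$, and $|b_j|\leq1/2$ for $j\geq2$.

By integrality, $g(e_1)\geq1$, $g(-e_1)\geq0$, and $g(e_j)+g(-e_j)\geq0$ for $j\geq2$. Since $\Delta g(0)\leq1$, the last sums vanish. Therefore $|g(e_j)-b_j|\leq1/2K$, which forces $g(e_j)=0$ and $|b_j|\leq1/2K$.

It follows that $g(y)\geq b_1y_1-\gamma$ on $\square_R(0)$. So in this cube $g\geq1$ on the layer $y_1=1$, and $g\geq0$ on the layers $y_1=0$ and $y_1=-1$. If $0\leq t<R$ and $g(te_2)=0$, then
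$$\zeta(te_2)\geq\Delta g(te_2)\geq1+g((t+1)e_2).$$
Thus $te_2$ is a hole and $g((t+1)e_2)=0$. By induction we find $R$ consecutive holes, a contradiction.
\end{proof}

\begin{definition}
Let $g:\ZZ^n\to\ZZ_{\geq0}$ be bounded. For $z,q\in\ZZ^n$ consider the affine function
$$\lambda_{z,q}(x)=g(z)+q\cdot(x-z)-K|q|^2/2.$$
The pair $(z,q)$ is {\it allowed} at $x\in\RR^n$ if $|x-z-Kq|_\infty\leq A$. Let $\hat g(x)$ be the minimum of $\lambda_{z,q}(x)$ over the allowed pairs. The pairs attaining it are called {\it optimal} at $x$.
\end{definition}

Since $K$ is even, $\lambda_{z,q}$ has integer coefficients. We will use the identity
\begin{equation}\label{eq_square}
g(z)+\frac{|x-z|^2}{2K}=\lambda_{z,q}(x)+\frac{|x-z-Kq|^2}{2K}.
\end{equation}
For an allowed pair the last term is at most $1/32$. Hence the minimum is attained and $\hat g\geq-1$. Taking $q=0$ shows that $\hat g\leq\max g$ everywhere, and that $\hat g\leq g$ on $\ZZ^n$.

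\begin{proposition}\label{prop_hat}
Let $U\subset\RR^n$ be open and convex. Suppose that $\Delta g\leq\zeta$ at all sites within distance $3\sqrt{K(1+\max g)}$ of $U$. Then $\hat g$ is concave on $U$. If $(z,q)$ is optimal at $x\in U$, then
\begin{enumerate}
\item[(a)] $\hat g\leq\lambda_{z,q}$ on $U$, with equality at $x$;
\item[(b)] each site $y$ with $|y-(x-Kq)|_\infty\leq1$ lies in a trap or satisfies $\Delta g(y)\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x\in U$ and an optimal pair $(z,q)$. Let $z_0$ minimize $g(y)+|x-y|^2/2K$ over $y\in\ZZ^n$. Both $z_0$ and, by \eqref{eq_square}, $z$ are within $\sqrt{2K(1+\max g)}$ of $x$. So $\Delta g\leq\zeta$ on $\square_{3A}(z_0)$ and on $\square_{3A}(z)$.

Lemma~\ref{lem_touch} applies at $z_0$ with $b=(x-z_0)/K$. It gives $q_0$ such that $(z_0,q_0)$ is allowed at $x$. By \eqref{eq_square}, for every site $y$ we have
$$\lambda_{z,q}(x)\leq\lambda_{z_0,q_0}(x)\leq g(z_0)+\frac{|x-z_0|^2}{2K}\leq g(y)+\frac{|x-y|^2}{2K}.$$
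Applying \eqref{eq_square} to the pair $(y,q)$, we get
$$w(y):=g(y)-g(z)-q\cdot(y-z)=\lambda_{y,q}(x)-\lambda_{z,q}(x)\geq-\frac{|x-y-Kq|^2}{2K}.$$
On $\square_{3A+1}(z)$ the right side is at least $-25nA^2/2K>-1$. Since $w$ is integer-valued, $w\geq0$ on this cube.

Apply Lemma~\ref{lem_boxes} with $r=3A$. Each $y\in\square_{2A}(z)$ either is a zero of $w$, and then $\Delta g(y)=\Delta w(y)\geq0$, or lies in a trap. This proves (b). In both cases there is a zero of $w$ in $\square_R(y)$.

Let $|x'-x|_\infty\leq1$. A site nearest to $x'-Kq$ lies in $\square_{2A}(z)$. So there is a zero $z'$ of $w$ with $|x'-Kq-z'|_\infty\leq R+\frac12\leq A$. The pair $(z',q)$ is allowed at $x'$, and $\lambda_{z',q}=\lambda_{z,q}$. Therefore $\hat g(x')\leq\lambda_{z,q}(x')$.

The slopes of optimal pairs are bounded, so this inequality shows that $\hat g$ is continuous on $U$. It also shows that near each point $\hat g$ lies below an affine function touching it at that point. A continuous function with this property is concave, and its local supporting functions are global ones. This gives (a).
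\end{proof}

\section{Proof of Theorem~\ref{th_trop}}\label{sec_trop}

There are no holes here, so we take $R=1$ and $g=H$. Lemma~\ref{lem_action} and Corollary~\ref{cor_height} give $H\leq CL$. Let $a$ be the least coefficient vector of $f=f_{\Omega,P}$, and let $\mathcal A_i$ be its set of active slopes at $p_i$.

\subsection*{Part (a)}
By Proposition~\ref{prop_hat}, the functions $G_L(x)=\hat H(Lx)/L$ are concave on any compact convex subset of $\Omega^\circ$ for large $L$. They are uniformly bounded. Let $G\geq0$ be a locally uniform limit along a subsequence.

On compact sets the slopes of $G_L$ are uniformly bounded. So $G_L$ is there a minimum of affine functions with slopes in a fixed finite subset of $\ZZ^n$, and so is $G$. Thus $G$ is a non-negative tropical series.

Suppose that $G$ is affine with slope $q$ near a point $p$. For large $L$, every optimal pair at a point of a fixed smaller neighborhood, scaled by $L$, has slope $q$. Indeed, these slopes are integer and converge to $q$. Proposition~\ref{prop_hat}(b) with $x=y+Kq$ gives
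\begin{equation}\label{eq_flat}
\Delta H(y)\geq0\quad\text{for all sites $y$ with $y/L$ in a fixed neighborhood of $p$.}
\end{equation}
Since $\Delta H(x_i)\leq-1$, we conclude that $P\subset V(G)$, whence $G\geq f$. As $H\geq\hat H$, this proves (a) on compact subsets of $\Omega^\circ$. Near $\partial\Omega$ we have $H\geq0$ while $f$ is uniformly small.

\subsection*{Part (b)}
By (a) and Lemma~\ref{lem_action}, it suffices to find a series with integer coefficients which is non-negative on $L\Omega$, is at most $Lf(x/L)+o(L)$, and has negative Laplacian at each $x_i$. In the lattice polytope case, $Lf(x/L)$ is such a series by Lemma~\ref{lem_least}(b) and \eqref{eq_super}.

In general, let $f^L$ have coefficients $\lceil La_q\rceil$, so that $0\leq f^L(x)-Lf(x/L)\leq1$. Let $y$ be a site nearest to $Lp_i$ and let $\lambda$ be a monomial of $f^L$ active at $y$. Choose a monomial $\lambda'$ of $f^L$ with a different slope, belonging to $\mathcal A_i$. Then $\lambda'(y)-\lambda(y)\leq C$, because $f$ is Lipschitz near $p_i$. Walk from $y$ in a coordinate direction in which $\lambda'-\lambda$ decreases. After at most $C+1$ steps we have $f^L<\lambda$. At the site just before this first happens, $\Delta f^L<0$. Taking this site as $x_i$ gives a proper rounding at bounded distance.

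For the generic statement, form the bipartite multigraph joining each $p_i$ to the elements of $\mathcal A_i$, with all unraised slopes merged into one root vertex. Suppose that it has a cycle. Each point $p_i$ of the cycle gives an equality $(q_i-q_i')\cdot p_i=a_{q_i'}-a_{q_i}$ with $q_i\neq q_i'$. When we sum these, the raised coefficients cancel. So $\sum(q_i-q_i')\cdot p_i$ is zero or a difference of two values of $h$. Outside countably many hyperplanes this cannot happen, and the graph is a forest.

Take any rounding, and modify the coefficients $b_q=\lceil La_q\rceil$ as follows. Traverse each tree, starting from the root if it is present and from any slope otherwise. On reaching $p_i$ from a slope $q$, set $b_{q'}=b_q+(q-q')\cdot x_i$ for the other $q'\in\mathcal A_i$. Only finitely many coefficients change, all of them raised, and each changes by $o(L)$. So for large $L$ we still have $b_q\geq Lh(q)$ for all $q$. The monomials of $\mathcal A_i$ are equal at $x_i$, and the others are larger there. By \eqref{eq_super} this series is as required.

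\subsection*{Part (c)}
For a smooth function $\chi$ with compact support in $\Omega^\circ$, summation by parts gives
\begin{equation}\label{eq_parts}
\sum_x(\phi-\phi^\circ)(x)\chi(x/L)=-L^{-2}\sum_{x\in\Omega_L}H(x)\big(\tr D^2\chi(x/L)+O(1/L)\big).
\end{equation}
This yields the convergence of measures, since the $k$ added grains are negligible. The support of $-\tr D^2f$ is $V(f)$. So every neighborhood of a point of $V(f)$ eventually meets $L^{-1}\{\phi^\circ<2n-1\}$.

Conversely, for a proper rounding every limit $G$ in part (a) equals $f$. So \eqref{eq_flat} holds near each $p\in\Omega^\circ\setminus V(f)$ for large $L$, and there $\phi^\circ=2n-1$. \qed

\section{Traps and random grains}

\begin{lemma}\label{lem_trap}
\begin{enumerate}
\item[(a)] If $x$ lies in a trap $B$ whose sides have at most $r$ sites, then there is a function $b_x:\ZZ^n\to\{0,\dots,r\}$, supported in $B$, with $\Delta b_x\leq1_{\partial B}-\delta_x$.
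\item[(b)] The state $2n-1-\zeta+\delta_x$ on $\ZZ^n$ topples infinitely often if and only if $x$ is live.
\item[(c)] We have $\theta>0$ for all $\e<1$, and $\theta=1-\e-O(\e^{2n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $B=\prod_i[\alpha_i,\beta_i]$ put $t(y)=\min_i\min(y_i-\alpha_i+1,\ \beta_i+1-y_i)$. Let $b_x=\min(t,t(x))$ on $B$ and $b_x=0$ elsewhere. On $B\cup\partial B$ this is a tropical polynomial with two slopes active at $x$, so $\Delta b_x\leq-\delta_x$ on $B$. On $\partial B$ the Laplacian is $1$, and elsewhere it is $0$.

(b) If $x$ is a hole, nothing topples. If $x$ lies in a trap, use (a) and Lemma~\ref{lem_action}. Conversely, suppose that $x$ is not a hole and the toppling function $w$ has finite support. Then $w(x)>0$ and $\Delta w\leq\zeta$. By the first paragraph of the proof of Lemma~\ref{lem_boxes}, the component of $x$ in $\{w>0\}$ is a trap.

(c) A box with sides $l_1,\dots,l_n$ has $|\partial B|\geq2\sum l_i$. Hence $\sum_{B\ni0}\e^{|\partial B|}\leq(\sum_{l\geq1}l\e^{2l})^n$, which is finite, and is $O(\e^{2n})$ as $\e\to0$. Harris' inequality gives
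$$(1-\e)\prod_{B\ni0}\big(1-\e^{|\partial B|}\big)\leq\theta\leq1-\e.\qedhere$$
\end{proof}

From now on we are in the setting of Theorem~\ref{th_main}. Put
$$m=N^{1/n}\to\infty,\qquad s=L/m\to\infty,\qquad R=\lceil(\log s)^2\rceil.$$
A given grain lands at a given site with probability at most $C/L^n$. Call a site {\it $r$-live} if it is not a hole and lies in no trap whose sides have at most $r$ sites. The probability $\theta_r$ of this event decreases to $\theta$ as $r\to\infty$.

Let $\zeta'$ be obtained from $\zeta$ by deleting all holes which belong to $R$ consecutive holes on a line parallel to an axis. Then $\zeta'$ is $R$-sparse. Let $Z$ be the set of deleted holes in $\Omega_L$.

\begin{lemma}\label{lem_prob}
For each fixed $r$, the following hold in probability.
\begin{enumerate}
\item[(a)] Only $o(N)$ grains have another grain within $|\cdot|_\infty$-distance $2r$.
\item[(b)] The measures $N^{-1}\sum\eta(x)\delta_{x/L}$ converge weakly to $\theta_r\mu$ if the sum is over $r$-live sites, and to $\theta\mu$ if it is over live sites.
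\item[(c)] $\sum_{j\geq2}|\{\eta\geq j\}|^{1/n}=o(m)$.
\item[(d)] $|Z|=o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The expected number of pairs of distinct grains at such a distance is at most $C_rN^2/L^n=o(N)$.

(b) Only $o(N)$ grains miss $\Omega_L$. Whether $x$ is $r$-live depends only on the holes in $\square_r(x)$. Integrate a continuous function against the first measure and condition on the grains. The conditional mean converges to the required limit by the law of large numbers. The conditional variance is at most $CN^{-2}$ times the number of pairs of grains within distance $2r$, including equal ones, so it tends to zero. For live sites, note that the expected fraction of grains at sites which are $r$-live but not live is at most $\theta_r-\theta$.

(c) We have $\mathbb E|\{\eta\geq j\}|\leq CL^n(Cs^{-n})^j$. By Jensen's inequality, the expectation of the sum is $O(Ls^{-2})=O(m/s)$.

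(d) We have $\mathbb E|Z|\leq CL^nR\e^R=CNs^nR\e^R=o(N)$.
\end{proof}

We shall use twice the following standard reduction. Given countably many statements of convergence in probability, each subsequence has a further subsequence along which all of them hold almost surely. To prove a new convergence in probability, it is enough to prove it almost surely along such subsequences.

\section{The upper bound}\label{sec_upper}

The first statement is deterministic and needs no genericity.

\begin{proposition}\label{prop_upper}
Let $L,m\to\infty$ and $P\subset\Omega_L$. Suppose that $m^{-n}\sum_{x\in P}\delta_{x/L}$ converges weakly to a finite measure $\nu$ with $\nu(\partial\Omega)=0$. Then $f_P(Lx)/(Lm)\leq F_\nu(x)+o(1)$ uniformly on $\Omega$.
\end{proposition}

\begin{proof}
The concave functions $G_L(x)=f_P(Lx)/(Lm)$ are non-negative and uniformly bounded by Corollary~\ref{cor_height}. Let $G$ be a locally uniform limit in $\Omega^\circ$ along a subsequence. Fix $\delta>0$ and put
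$$\psi=(1+\delta)F_\nu+\delta,\qquad\psi^*(\xi)=\max_{x\in\Omega}(\psi(x)-\xi\cdot x)\geq h(\xi)+\delta.$$
Consider the open sets $E=\{x\in\Omega^\circ:G(x)>\psi(x)\}$ and
$$\Sigma=\{\xi\in\RR^n:\ G(x)-\xi\cdot x>\psi^*(\xi)\text{ for some }x\in\Omega^\circ\}.$$
Since $\partial^+\psi(E)\subset\Sigma$, we have $|\Sigma|\geq(1+\delta)^n\nu(E)$.

Let $\Sigma'\subset\Sigma$ be a finite union of closed cubes, and let $a_q$ be the coefficients of $f_P$. For every $x\in\Omega$ we have $a_q/(Lm)\geq G_L(x)-q\cdot x/m$. By compactness of $\Sigma'$, there is $\gamma>0$ such that for large $L$
$$\frac{a_q}{Lm}\geq\psi^*(q/m)+\gamma\quad\text{for all }q\in\ZZ^n\cap m\Sigma'.$$
In particular, all these slopes are raised. If one of them is active at $x\in P$, then $G_L(x/L)\geq\psi(x/L)+\gamma$. So Lemma~\ref{lem_least}(a) gives
$$|\ZZ^n\cap m\Sigma'|\leq\#\{x\in P:\ G_L(x/L)\geq\psi(x/L)+\gamma\}.$$

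Let $Y\subset\Omega^\circ$ be compact. For large $L$, the points $x/L$ counted on the right lie in the closed set $(Y\cap\{G\geq\psi+\gamma/2\})\cup(\Omega\setminus Y^\circ)$. Dividing by $m^n$ and passing to the limit, we get $|\Sigma'|\leq\nu(E)+\nu(\Omega\setminus Y^\circ)$. Exhausting $\Omega^\circ$ and $\Sigma$ gives $|\Sigma|\leq\nu(E)$.

The two bounds on $|\Sigma|$ force $\nu(E)=|\Sigma|=0$. So $\Sigma$ is empty, and hence so is $E$. Letting $\delta\to0$, we obtain $G\leq F_\nu$.

To reach the boundary, fix $x_0\in\Omega^\circ$ and a small $t>0$. By concavity, $(1-t)G_L(x)\leq G_L((1-t)x+tx_0)$ for all $x\in\Omega$. The points on the right range over a compact subset of $\Omega^\circ$, and $F_\nu$ is uniformly continuous.
\end{proof}

\begin{corollary}\label{cor_upper}
We have $H(x)/(Lm)\leq\theta^{1/n}F(x/L)+o(1)$ uniformly on $\Omega_L$, in probability.
\end{corollary}

\begin{proof}
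Fix $r\geq1$. Call a site occupied if $\eta\geq1$ there. Let $P$ consist of the occupied sites which are $r$-live or are within $|\cdot|_\infty$-distance $2r$ of another occupied site. Let $P'$ be the set of remaining occupied sites.

For $x\in P'$ put $b_x=0$ if $x$ is a hole, and take $b_x$ from Lemma~\ref{lem_trap}(a) otherwise. In both cases $\Delta b_x\leq\zeta1_{\square_r(x)}-\delta_x$. The cubes $\square_r(x)$, $x\in P'$, are disjoint. So $b=\sum_{x\in P'}b_x$ satisfies $0\leq b\leq r$ and $\Delta b\leq\zeta-1_{P'}$. By Lemma~\ref{lem_action},
$$H\leq f_P+b+\sum_{j\geq2}f_{\{\eta\geq j\}}.$$
The last two terms are $o(Lm)$ by Corollary~\ref{cor_height} and Lemma~\ref{lem_prob}(c). By Lemma~\ref{lem_prob}(a),(b), Proposition~\ref{prop_upper} applies to $P$ with $\nu=\theta_r\mu$, almost surely along subsequences. Finally, $F_{\theta_r\mu}=\theta_r^{1/n}F$ and $\theta_r\to\theta$.
\end{proof}

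\section{Counting tropical polynomials}\label{sec_count}

Let $g=H+f_Z$ on $L\Omega\cap\ZZ^n$, and let $g=0$ elsewhere. By Corollary~\ref{cor_height} and Lemma~\ref{lem_prob}(d),
\begin{equation}\label{eq_g}
\Delta g\leq\zeta'-\eta\ \text{ on }\Omega_L,\qquad\max|g-H|=o(Lm)\ \text{ in probability}.
\end{equation}
Put $\Lambda=1+\max F$. By Corollary~\ref{cor_upper}, $\max g\leq\Lambda Lm$ with probability tending to one.

We apply Section~\ref{sec_rigid} to $g$ and $\zeta'$, so $K=16n^3R^4=O((\log s)^8)$. When $\max g\leq\Lambda Lm$, the distance in Proposition~\ref{prop_hat} is $O(L\sqrt{K/s})=o(L)$. Hence, for large $L$, that proposition applies to $LU$ for any fixed open convex set $U$ with closure in $\Omega^\circ$. Note that a trap for $\zeta'$ is also a trap for $\zeta$.

\begin{proposition}\label{prop_count}
Let $Q\subset\Omega^\circ$ be a closed cube. Let $W\subset\RR^n$ be a finite union of closed cubes of a grid $\delta\ZZ^n$, and let $\beta>|W|$. Denote by $\mathcal E(Q,W,\beta)$ the event that
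\begin{enumerate}
\item[(i)] $\max g\leq\Lambda Lm$;
\item[(ii)] every pair $(z,q)$ which is optimal at a point of $LQ$ has $q\in mW$;
\item[(iii)] at least $\beta N$ of the added grains land at live sites of $LQ$.
\end{enumerate}
Then the probability of $\mathcal E(Q,W,\beta)$ tends to zero.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $Q$, $W$, $\delta$ and $\Lambda$. Put $S=\ZZ^n\cap mW$. On the event in question define
$$a_q=\Big\lceil\max_{y\in LQ}\big(\hat g(y)-q\cdot y\big)\Big\rceil,\qquad q\in S.$$
If $(z,q)$ is optimal at a point of $LQ$, then $\lambda_{z,q}(y)=q\cdot y+a_q$. This follows from Proposition~\ref{prop_hat}(a), since $\lambda_{z,q}$ has integer coefficients. Hence
\begin{equation}\label{eq_poly}
\hat g(y)=\min_{q\in S}(q\cdot y+a_q)\quad\text{on }LQ.
\end{equation}

{\it Step 1: there are few vectors $a$.} Before rounding up, $a_q$ is a convex function of $q\in\RR^n$. It is $CL$-Lipschitz, and on $mW$ it is bounded in absolute value by $CLm$.

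Let $W$ consist of $J$ cubes and put $l=\lfloor\delta m\rfloor+1$. Then $S$ is covered by at most $Jl^{n-1}$ rows parallel to $e_1$, each consisting of at most $l$ consecutive points of $S$. Along a row, the first two values of $a$ have at most $(CLm)^2$ possibilities. The second differences of $a$ are integers, each is at least $-1$, and their sum is at most $CL$ by telescoping. So they can be chosen in at most $\binom{\lceil CL\rceil+2l}{l}\leq(C's)^l$ ways.

Therefore $a$ belongs to a deterministic set $\mathcal C\subset\ZZ^S$ with
$$\log|\mathcal C|\leq Jl^n\log(C's)+2Jl^{n-1}\log(CLm)=(|W|+o(1))N\log s.$$
Here we used $\log(Lm)=\log s+2\log m$ and $m,s\to\infty$.

{\it Step 2: each vector $a$ confines the grains to a small set.} Fix $\tau\in(0,1)^n$ such that $1,\tau_1,\dots,\tau_n$ are linearly independent over $\mathbb Q$. For $a\in\mathcal C$ and $x\in\ZZ^n$, the minimum of $q\cdot(x+\tau)+a_q$ over $S$ is attained at a unique slope $q_a(x)$. Minimality gives $(q_a(x)-q_a(x'))\cdot(x-x')\leq0$. Hence the map
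$$\pi_a(x)=x-Kq_a(x)$$
does not decrease distances. In particular, it is injective.

Let $Q^-$ be the set of sites of $LQ$ at distance more than $K\max_{q\in S}|q|+\sqrt n$ from the boundary of $LQ$. Then $\pi_a(Q^-)\subset LQ$. The deterministic set $T_a=(LQ\cap\ZZ^n)\setminus\pi_a(Q^-)$ satisfies
$$|T_a|=|LQ\cap\ZZ^n|-|Q^-|\leq CKmL^{n-1}=CL^nK/s.$$

Now suppose that the event occurs, and let $a$ be its coefficient vector. For $x\in Q^-$, the slope of an optimal pair at $x+\tau$ attains the minimum in \eqref{eq_poly}, so it equals $q_a(x)$. If $y=\pi_a(x)$ is live, then Proposition~\ref{prop_hat}(b) gives $\Delta g(y)\geq0$. Also $\zeta'(y)=0$, so $\eta(y)=0$ by \eqref{eq_g}. Thus all grains at live sites of $LQ$ lie in $T_a$.

{\it Step 3: the union bound.} For a fixed $a$, the grains fall into $T_a$ independently, each with probability at most $CK/s$. So the probability of the event is at most
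$$|\mathcal C|\cdot2^N(CK/s)^{\beta N}=\exp\big((|W|-\beta+o(1))N\log s\big),$$
because $\log K=o(\log s)$. This tends to zero.
\end{proof}

\section{Proof of Theorem~\ref{th_main}}

We use the comparison principle \cite[Chapter 2]{Fi}: let $G_1,G_2$ be concave and continuous on the closure of a bounded open convex set $U$. If $G_1\geq G_2$ on $\partial U$ and $\MA(G_1)\geq\MA(G_2)$ in $U$, then $G_1\geq G_2$ in $U$.

By Corollary~\ref{cor_upper}, it remains to bound $H$ from below. Pass to a subsequence along which, almost surely, the following hold:
\begin{itemize}
\item the convergences in Lemma~\ref{lem_prob}(b) and \eqref{eq_g};
\item $\max g\leq\Lambda Lm$ eventually;
\item each event $\mathcal E(Q,W,\beta)$ with rational data and $\beta>|W|$ eventually fails.
\end{itemize}
Fix such an outcome. The functions $G_L(x)=\hat g(Lx)/(Lm)$ are uniformly bounded, and are eventually concave on each compact convex subset of $\Omega^\circ$. Let $G$ be any of their locally uniform subsequential limits. It is concave and non-negative.

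We claim that $|\partial^+G(Q)|\geq\theta\mu(Q)$ for each closed rational cube $Q\subset\Omega^\circ$. Suppose not. The set $\partial^+G(Q)$ is compact. So it lies in the interior of a finite union $W$ of cubes of a dyadic grid with $|W|<\beta<\theta\mu(Q)$, for some rational $\beta$.

Supporting slopes of $G_L$ at points of $Q$ are uniformly bounded, and their limit points lie in $\partial^+G(Q)$. Hence they eventually lie in $W$, which gives condition (ii) of Proposition~\ref{prop_count}. Condition (iii) holds eventually by Lemma~\ref{lem_prob}(b). So $\mathcal E(Q,W,\beta)$ occurs for all large $L$ of the subsequence. This contradiction proves the claim.

Since $\mu$ has a density, the $\mu$-measure of an open set is approximated by that of finite unions of disjoint closed rational cubes inside it. Therefore
$$\MA(G)\geq\theta\mu=\MA(\theta^{1/n}F)$$
on open sets, and by regularity on all Borel sets. Given $\delta>0$, apply the comparison principle to $G+\delta$ and $\theta^{1/n}F$ on a slightly shrunken copy of $\Omega$ on whose boundary $F\leq\delta$. Letting the copy grow and $\delta\to0$, we obtain $G\geq\theta^{1/n}F$.

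As $g\geq\hat g$ on $\ZZ^n$, \eqref{eq_g} now gives $H(x)/(Lm)\geq\theta^{1/n}F(x/L)-o(1)$ for $x/L$ in any compact subset of $\Omega^\circ$. Near $\partial\Omega$ we have $H\geq0$ while $F$ is uniformly small. This proves the uniform convergence. The convergence of measures follows from \eqref{eq_parts}. \qed

\section{Necessity of the hypotheses}\label{sec_sharp}

In both remarks $\e=0$.

\begin{remark}
Dilution is necessary. Let $\Omega$ be a cube, and suppose that the conclusion of Theorem~\ref{th_main} holds along a sequence with $N/L^n\to p\in(0,\infty)$. Since $\phi-\phi^\circ\leq2n-1+\eta$, the measure $-\tr D^2F$ has a bounded density. By concavity, $D^2F$ is bounded, so $F$ is $C^1$ up to the boundary. As $F$ vanishes on the faces, its gradient vanishes at a vertex of the cube. Concavity then gives $F\leq0$, which is false.
\end{remark}

\begin{remark}
Randomness cannot be replaced by equidistribution. Let $\Omega=[0,t]\times[0,1]^{n-1}$ and add one grain at each site of $\Omega_L\cap s\ZZ^n$, where $s$ is an integer with $1\ll s\ll L$. These grains become uniformly distributed. By affine rescaling, the formula of Theorem~\ref{th_main} would give $\max H\sim c_nt^{2/n}L^2/s$ with $c_n>0$.

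Consider, however, a tropical polynomial in the first coordinate alone, whose slope drops by one at each multiple of $s$. It can be chosen non-negative on $L\Omega$, with integer coefficients and maximum $(t^2/8+o(1))L^2/s$. It bounds $H$ by Lemma~\ref{lem_action}. For small $t$ this is less than the predicted value.
\end{remark}

\end{document}
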